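\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\frakt}{\mathfrak{t}}
\DeclareMathOperator{\Aut}{Aut}

\title[Torelli groups of Stein surfaces]{Simply-connected Stein surfaces can have infinitely generated Torelli groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the group of exotic diffeomorphisms of a compact simply-connected Stein surface need not be finitely generated. The examples are Milnor fibers. For eleven of Arnold's fourteen exceptional unimodal singularities, and for an infinite series of bimodal singularities, the homologically trivial products of Dehn twists generate a subgroup of infinite rank in the abelianized Torelli group.
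\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $M$ be a compact oriented simply-connected smooth 4-manifold with intersection form $Q_M$, and let $\Diff(M,\partial)$ be the group of diffeomorphisms supported away from $\partial M$. The {\it Torelli group} of $M$ is
\[
T(M)=\ker\big(\pi_0(\Diff(M,\partial))\to\Aut(Q_M)\big).
\]
When $\partial M$ is a rational homology sphere, every element of $T(M)$ is topologically isotopic to the identity relative to the boundary \cite{OP}. So $T(M)$ is the group of exotic diffeomorphisms of $M$.

Closed simply-connected manifolds of dimension at least six have finitely generated Torelli groups, by Sullivan's work \cite{Sul}. Ruberman \cite{Rub} discovered that this fails in dimension four, and many further examples are now known \cite{Bar23,Kon24,Bar26}; see \cite{Kon26} for a survey. These constructions depend on connected summands such as $S^2\times S^2$ or $\mathbb{CP}^2$. A Stein surface has no such summand, as it contains no homologically essential sphere of square at least $-1$ \cite{LiMa}. This leaves the question whether a simply-connected Stein surface, for instance an affine algebraic surface, must have finitely generated Torelli group. (Without simple connectivity, $S^1\times D^3$ already has infinitely generated mapping class group \cite{BG}.) We answer the question in the negative:

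\begin{thm}\label{thm:exist}
There are compact simply-connected Stein surfaces $M$ with rational homology sphere boundary such that $H_1(T(M);\Q)$ is infinite-dimensional. The interior of one of them is the affine surface $x^2+y^3+z^8=1$.
\end{thm}

The diffeomorphisms all come from algebraic geometry. Let $M$ be the Milnor fiber of an isolated hypersurface singularity in $\C^3$. The {\it smooth monodromy group} $\Theta\subset\pi_0(\Diff(M,\partial))$ is generated by the Dehn twists in the finitely many spheres of a distinguished basis of vanishing cycles. Its image in $\Aut(Q_M)$ is the classical monodromy group, and the kernel $\Theta\cap T(M)$ measures the difference between the two.

Konno, Lin, Mukherjee and Mu\~noz-Ech\'aniz \cite{KLMM1} found an element of infinite order in this kernel for weighted homogeneous singularities of geometric genus $p_g=1$ with rational homology sphere link. That element is the Dehn twist along the boundary; see \cite{KLMM2} for higher genus. We show that the kernel can be far larger than a cyclic group:

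\begin{thm}\label{thm:main}
Let $M$ be the Milnor fiber of one of:
\begin{itemize}
\item An exceptional unimodal singularity other than $E_{12}$, $Z_{11}$, $Q_{10}$. These are
\[
E_{13},\ E_{14},\ Z_{12},\ Z_{13},\ Q_{11},\ Q_{12},\ W_{12},\ W_{13},\ S_{11},\ S_{12},\ U_{12}.
\]
\item An isolated hypersurface singularity with $p_g=1$, whose minimal resolution has $K^2=-1$, and whose link has finite non-zero first homology. These include $E_{18}$, $E_{19}$ and $J_{3,p}$ for every $p\geq0$.
\end{itemize}
Then $\Theta\cap T(M)$ spans an infinite-dimensional subspace of $H_1(T(M);\Q)$. In particular, neither $T(M)$ nor $\Theta\cap T(M)$ is finitely generated.
\end{thm}

The singularity $x^2+y^3+z^8$ has type $E_{14}$, so Theorem \ref{thm:exist} follows. Theorem \ref{thm:main} is deduced from a criterion on the resolution lattice that makes sense for every hypersurface singularity with $p_g=1$ and rational homology sphere link (Theorem \ref{thm:criterion}).

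There is also a symplectic consequence. Let $T(M,\omega)$ be the group of symplectic isotopy classes of compactly supported symplectomorphisms of the interior of $M$ that act trivially on homology. The square of a Dehn twist in a Lagrangian sphere belongs to $T(M,\omega)$. The result of \cite{KLMM1} implies that such squares need not generate this group. In our examples they fall short by an infinitely generated quotient:

\begin{cor}\label{cor:symp}
Let $M$ be as in Theorem \ref{thm:main}. The quotient of $T(M,\omega)$ by the subgroup generated by all squared Dehn twists has abelianization of infinite rank.
\end{cor}

We do not decide whether the full group $\pi_0(\Diff(M,\partial))$ is finitely generated. Our method also gives no information when $p_g\geq2$, or for the three exceptional singularities left out above.

\subsection{Methods}

The usual way to prove infinite generation is to compute 1-parameter Seiberg--Witten invariants with a connected sum formula. No such formula is available for a Milnor fiber, and we compute no invariant of any individual diffeomorphism.

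We argue by contradiction instead. A relation among lifts of lattice automorphisms produces a smooth family over a surface, and gauge theory constrains such families. Baraglia and Konno \cite{BK} use this scheme, with a commutator relation and a family over the torus, to detect exotic diffeomorphisms. Here the relations are those that would have to hold if the abelianization had finite rank.

Our constraint says that a certain Euler number vanishes when the Fr\o yshov inequality is violated. Over a closed base, constraints of this kind are due to Baraglia \cite{Bar21} for closed fibers, and to Konno and Taniguchi \cite{KT}, modulo 2, for fibers with boundary. We need a rational version over a base with boundary, along which there are no monopoles. To arrange this, we move the spin$^c$ structure along an infinite orbit of the monodromy group. Playing an infinite orbit against the finiteness of a gauge-theoretic invariant is an old idea; see \cite{FM,Rub}.

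\section{Obstruction to finite generation}\label{sec:obstruction}

In this section $M$ is a compact oriented simply-connected smooth 4-manifold with $b_+(M)=2$, whose boundary $Y$ is a rational homology sphere. We fix a metric on $Y$ and a collar. All metrics on $M$ are products on the collar, and all diffeomorphisms are the identity there.

The intersection form is non-degenerate on $H^2(M;\R)$. We identify a spin$^c$ structure on $M$ with its first Chern class $c$, a characteristic element of the lattice $H^2(M;\Z)$, and we write $\frakt_c$ for its restriction to $Y$. Let $\delta(Y,\frakt)$ be the Fr\o yshov invariant with rational coefficients, defined from the Seiberg--Witten Floer spectrum as in \cite{Man16}. Put
\[
k(c)=\frac{c^2-\sigma(M)}{8}-\delta(Y,\frakt_c).
\]
This is an integer. With our conventions, the Fr\o yshov inequality says that the same expression is at most zero for a negative-definite manifold.

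\subsection{Vanishing of the Euler number}

Let $\Gr_+$ be the space of positive-definite planes in $H^2(M;\R)$. It is contractible, so the planes can be oriented coherently. Given a metric on $M$, let $\hat M$ be obtained by attaching a cylindrical end. The self-dual $L^2$ harmonic forms on $\hat M$ define a point of $\Gr_+$ \cite{APS}.

Let $\mathcal D_c\subset\Diff(M,\partial)$ be the subgroup preserving $c$ and the orientation of the positive planes. Consider a bundle $E\to B$ with fiber $M$ and structure group $\mathcal D_c$, equipped with a fiberwise metric. The self-dual harmonic forms give an oriented plane bundle $H^+(E)\to B$. Projecting $c$ orthogonally to each plane gives a section $c^+$.

The bundle $E$ carries a fiberwise spin$^c$ structure of class $c$ that is a product along $B\times Y$. Indeed, since $H^1(Y;\Z)=0$, every element of $\mathcal D_c$ lifts to an automorphism of the spin$^c$ structure that is the identity on the collar. The lifts of the identity form the group of maps $M\to S^1$ equal to $1$ on the collar, which is contractible.

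By a {\it monopole} we mean a solution of the unperturbed Seiberg--Witten equations on $\hat M$ with finite energy on the end. It may be reducible.

\begin{pro}\label{pro:euler}
Let $B$ be a compact oriented surface, possibly with boundary, and let $E\to B$ be as above. Suppose that $k(c)>0$. Suppose also that over $\partial B$ there are no monopoles of class $c$, and that $c^+$ has no zeros there. Then the Euler number of $H^+(E)$ relative to $c^+|_{\partial B}$ is zero.
\end{pro}

\begin{proof}
We use the finite-dimensional approximation of the Seiberg--Witten map of Manolescu \cite[Section 9]{Man03}, with the gauge fixing of Khandhawit \cite{Kha}. The version for families is in \cite[Section 2]{KT}. It provides a sequence of approximations, each consisting of:
\begin{itemize}
\item A finite-dimensional $S^1$-representation $V$ with an equivariant flow, and a closed ball $A\subset V$ that is an isolating neighborhood. Write $A^+$ for the set of points whose forward orbit stays in $A$.
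\item Vector bundles $W_i=W_i^\R\oplus W_i^\C$ over $B$ for $i=0,1$, where $S^1$ acts by scalars on the complex summands. We take $W_1$ to be trivial and identify it with its fiber.
\item An equivariant map $(f,r):D(W_0)\to W_1\times A$ on a disc bundle, and a number $\epsilon>0$. Here $f$ approximates the Seiberg--Witten map and $r$ approximates restriction to $Y$.
\end{itemize}
Put $C=\{x\in D(W_0):|f(x)|\leq\epsilon\}$. Far enough along the sequence, the cited constructions give the following.
\begin{itemize}
\item[(a)] The forward orbit of a point of $r(C)\cap A^+$ misses $\partial A$. The set $r(C\cap S(W_0))$ misses $A^+$, where $S(W_0)$ is the boundary sphere bundle.
\item[(b)] Suppose that infinitely many approximations have a point $x_n\in C$ with $r(x_n)\in A^+$. If the images of the $x_n$ in $B$ converge to $b$, then there is a monopole over $b$.
\item[(c)] The flow on $V^{S^1}$ is linear, with stable and unstable subspaces $V^s$ and $V^u$, and $A^+\cap V^{S^1}=A\cap V^s$. On the fixed set, $(f,\pr_{V^u}\circ r)$ is the restriction of a fiberwise affine map
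\[
\ell:W_0^\R\to W_1^\R\oplus V^u
\]
whose zeros all lie inside the disc bundle. The linear part of $\ell$ is injective, with cokernel $H^+(E)$.
\item[(d)] Let $(N,L)$ be an invariant index pair for the maximal invariant subset of $A$. The rational cohomology of $(N^{S^1},L^{S^1})$ is one-dimensional, in degree $t=\dim V^u$. Write $H^*_{S^1}(\mathrm{pt};\Q)=\Q[U]$. Let $h$ be the least integer such that $U^hH^t(N^{S^1},L^{S^1};\Q)$ lies in the image of $H^*_{S^1}(N,L;\Q)$. If $m_i$ is the complex rank of $W_i^\C$, then
\[
m_0-m_1-h=k(c).
\]
\end{itemize}
Property (b) is the compactness lemma from which (a) is proved. Property (d) is the definition of $\delta$ combined with the index theorem.

We first identify the constant term of $\ell$ in the cokernel. A self-dual $L^2$ harmonic form $\omega$ on $\hat M$ defines a functional
\[
(\eta,y)\longmapsto\int_M\eta\wedge\omega-\int_Yy\wedge\omega
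\]
on the target of $\ell$. A stable boundary value extends over the end as a decaying solution of $d^+a=0$. So by Stokes' theorem, these functionals vanish on the image of the linear part, and they give the identification of the cokernel in (c). The constant term of the Seiberg--Witten map is the self-dual curvature of a reference connection that is flat on the collar. Its pairing with $\omega$ is a fixed non-zero multiple of $c\cdot[\omega]$. Hence, up to this factor, the constant term of $\ell$ projects to a section of $H^+(E)$ that converges uniformly to $c^+$ along the sequence.

Next we use the hypothesis on $\partial B$. Set
\[
S'=S(W_0)\cup D(W_0)|_{\partial B},\qquad K_1=r(C),\qquad K_2=r(C\cap S').
\]
There are no monopoles over the compact set $\partial B$. By (a) and (b), we may therefore fix an approximation for which $K_2\cap A^+=\emptyset$. Together with the first part of (a), this is the hypothesis of \cite[Theorem 4]{Man03}. That theorem gives an invariant index pair with
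\[
K_1\subset N\subset A,\qquad K_2\subset L.
\]
In its proof, $L$ is obtained by flowing forward, inside $A$, the complement of a neighborhood of $A^+$. So we also have $L\cap A^+=\emptyset$. Applying $(f,r)$ on $C$ and collapsing everything else defines an equivariant map
\[
F:D(W_0)/S'\longrightarrow\big(D_\epsilon(W_1)/S_\epsilon(W_1)\big)\wedge N/L.
\]

All cohomology below has rational coefficients. The bundle $W_0^\R$ is orientable by (c). Let $\tau_i$ and $\tau_i^\R$ be the equivariant Thom classes of $W_i$ and $W_i^\R$. Since $L^{S^1}$ misses $V^s$, projection gives a map of pairs
\[
(N^{S^1},L^{S^1})\to(V^u,V^u\setminus0).
\]
Let $\theta\in H^t(N^{S^1},L^{S^1})$ be the pullback of the orientation class. The pullback of $\tau_1^\R\theta$ by the fixed part of $F$ is the relative Euler class defined by $\ell$. By (c) and our identification of the constant term, it equals $\pm e\,\tau_0^\R$, where $e\in H^2(B,\partial B)$ is the Euler class of $H^+(E)$ relative to $c^+|_{\partial B}$.

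By (d), there is a class $x\in H^*_{S^1}(N,L)$ restricting to $U^h\theta$. The Thom isomorphism gives $F^*(\tau_1x)=\alpha\tau_0$ for some $\alpha\in H^*(B,\partial B)[U]$. Restricting to the fixed set, we obtain
\[
\pm\,U^{m_1+h}\,e=\alpha\cdot\big(U^{m_0}+c_1(W_0^\C)\,U^{m_0-1}\big).
\]
So $\alpha$ has degree $2-2k(c)\leq0$, and hence lies in $H^0(B,\partial B)$. The left-hand side has no component in $H^0(B,\partial B)[U]$. It follows that $\alpha=0$, and therefore $e=0$.
\end{proof}

\subsection{A finiteness lemma}

Let $\mathcal T\subset\Diff(M,\partial)$ be the subgroup acting trivially on homology, so that $\pi_0(\mathcal T)=T(M)$. It is contained in every $\mathcal D_c$. If $E\to B$ has structure group $\mathcal T$, then $H^+(E)$ is pulled back from the contractible space $\Gr_+$. It therefore has a preferred homotopy class of nowhere zero sections, which we call the {\it constant framing}.

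\begin{lem}\label{lem:finite}
Let $E\to S^1$ be the mapping torus of an element of $\mathcal T$, with a fixed fiberwise metric, and let $q\in\Q$. For all but finitely many characteristic classes $c$ with $c^2=q$, the following hold:
\begin{itemize}
\item[(1)] There are no monopoles of class $c$ on any fiber.
\item[(2)] The section $c^+$ is nowhere zero and represents the constant framing.
\end{itemize}
\end{lem}

\begin{proof}
The fiberwise metric gives a compact path of metrics on $M$.

For (1), let $\mathcal L$ be the Chern--Simons--Dirac functional of $Y$, normalized to vanish at the flat reducible. There are finitely many spin$^c$ structures on $Y$, and for each of them the critical set is compact modulo gauge. So the critical values have a lower bound $\mathcal L_0$.

Let $(A,\Phi)$ be a monopole of class $c$. Along the end, $\mathcal L$ decreases to a critical value, so its value at $\partial M$ is at least $\mathcal L_0$. The equality of analytic and topological energy \cite[Section 4.5]{KM} then gives
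\[
\frac14\int_M|F_{A^t}|^2\leq-\pi^2q-2\mathcal L_0+\frac1{16}\int_M\mathrm{scal}^2.
\]
The right-hand side is bounded along the path. Thus $c$ lies in a bounded subset of $H^2(M;\R)$, which contains finitely many lattice points.

For (2), the harmonic planes trace a closed loop in $\Gr_+$. Extend it to a map of a closed disc, with image $D\subset\Gr_+$. For $\Pi\in D$, reversing the sign of the form on $\Pi^\perp$ gives a Euclidean norm, and these norms are uniformly equivalent. If $c^2=q$ and $c\perp\Pi$, then $c$ has squared norm $-q$. So only finitely many such $c$ are orthogonal to some plane in $D$. For every other $c$, the section $c^+$ extends over the disc without zeros.
\end{proof}

\subsection{Main obstruction}

Let $\Sigma$ be a closed oriented surface, and let $\rho:\pi_1(\Sigma)\to\Aut(Q_M)$ preserve the orientation of the positive planes. We write $H^+_\rho$ for a maximal positive-definite subbundle of the associated flat bundle. It is an oriented plane bundle, unique up to homotopy.

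\begin{thm}\label{thm:general}
Let $G$ be a subgroup of $\pi_0(\Diff(M,\partial))$, with image $\Gamma\subset\Aut(Q_M)$. Suppose that there is a characteristic class $c$ satisfying:
\begin{itemize}
\item[(i)] $k(c)>0$.
\item[(ii)] The orbit $\Gamma c$ is infinite.
\item[(iii)] There are a closed oriented surface $\Sigma$ and a homomorphism $\rho:\pi_1(\Sigma)\to\Gamma$, preserving $c$ and the orientation of the positive planes, such that $H^+_\rho$ has Euler number $e_\rho\neq0$.
\end{itemize}
Then $G\cap T(M)$ spans an infinite-dimensional subspace of $H_1(T(M);\Q)$.
\end{thm}

\begin{proof}
Assume that the span is generated by the classes of $f_1,\dots,f_m\in\mathcal T$. Fix a fiberwise metric on the mapping torus of each $f_j$. By (ii), there is $g\in G$ such that $c'=g\cdot c$ satisfies both conclusions of Lemma \ref{lem:finite} for all $m$ mapping tori. As $g$ is the identity on the boundary, $k(c')=k(c)$. Replacing $c$ by $c'$ and conjugating $\rho$, we may assume that these conclusions hold for $c$ itself.

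Lift the images under $\rho$ of standard generators of $\pi_1(\Sigma)$ to diffeomorphisms $a_i,b_i$ whose classes lie in $G$. They belong to $\mathcal D_c$, and
\[
f=\prod_i[a_i,b_i]
\]
represents an element of $G\cap T(M)$. Let $\Sigma_0$ be the complement of an open disc in $\Sigma$. The $a_i,b_i$ define a $\mathcal D_c$-bundle over $\Sigma_0$ whose boundary is the mapping torus of $f$. Its flat cohomology bundle extends over the missing disc as the flat bundle of $\rho$. Hence the Euler number of its $H^+$, relative to the constant framing on $\partial\Sigma_0$, is $e_\rho$.

By assumption, there are integers $n>0$ and $n_1,\dots,n_m$ with
\[
n[f]=\sum_jn_j[f_j]\quad\text{in }H_1(T(M);\Z)=H_1(B\mathcal T;\Z).
\]
First homology agrees with one-dimensional oriented bordism. So there is a $\mathcal T$-bundle over a compact oriented surface $B'$, giving a bordism from $n$ copies of the mapping torus of $f$ to a disjoint union of mapping tori of the $f_j^{\pm1}$. Attach $n$ copies of the bundle over $\Sigma_0$. The result is a $\mathcal D_c$-bundle $E\to B$ whose boundary consists of mapping tori of the $f_j^{\pm1}$. Extend the chosen metrics on these over all of $B$.

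The constant framing extends over $B'$. Thus the Euler number of $H^+(E)$ relative to the constant framing on $\partial B$ is $ne_\rho\neq0$. By our choice of $c$, there are no monopoles over $\partial B$, and $c^+$ represents the constant framing there. This contradicts Proposition \ref{pro:euler}.
\end{proof}

\begin{rmk}
The class $c=0$ can satisfy (i) and (iii), but never (ii). For $G$ with arithmetic image, the point will be to find a class of {\it negative} square that still violates the Fr\o yshov inequality.
\end{rmk}

\section{Finding diffeomorphisms and spin$^c$ structures}

We now verify the hypotheses of Theorem \ref{thm:general} for Milnor fibers. Conditions (ii) and (iii) are statements about lattices.

\begin{lem}\label{lem:lattice}
Let $\Lambda$ be a non-degenerate lattice of signature $(2,n)$ with $n\geq5$, and let $\Gamma\subset\Aut(\Lambda)$ have finite index. Then every $c\in\Lambda\otimes\Q$ with $c^2<0$ satisfies conditions {\rm(ii)} and {\rm(iii)} of Theorem \ref{thm:general}.
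\end{lem}

\begin{proof}
By the Borel density theorem, the Zariski closure of any finite index subgroup of $\Gamma$ contains $SO(2,n)$. This group fixes no non-zero vector, so the stabilizer of $c$ has infinite index in $\Gamma$. That proves (ii).

Over $\Q$, write $c^\perp=\langle a,b\rangle\oplus R$, where $a,b>0$ and $R$ is negative-definite of rank $n-1\geq4$. Choose a prime $p$ that is inert in $\Q(\sqrt{-ab})$. Then $p$ is not a norm from this field, so $\langle a,b\rangle$ does not represent $ap$. On the other hand, $R$ represents $-ap$, because the indefinite form $R\oplus\langle ap\rangle$ has rank at least five and is therefore isotropic. So $c^\perp$ contains an anisotropic rational subspace
\[
W\cong\langle a,b,-ap\rangle
\]
of signature $(2,1)$.

The elements of $\Gamma$ that act trivially on $W^\perp$ fix $c$, and they form an arithmetic subgroup of $O(W)$. As $W$ is anisotropic, this is a cocompact lattice in $O(2,1)$ \cite{BHC}. Choose a torsion-free subgroup of finite index inside the identity component. It is the fundamental group of a closed oriented hyperbolic surface $\Sigma$, the quotient of the space of negative lines in $W\otimes\R$. Let $\rho$ be its inclusion into $\Gamma$.

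Assigning to each negative line its orthogonal complement in $W\otimes\R$ defines a maximal positive-definite subbundle $H^+_\rho$. In the hyperboloid model this is the tangent bundle of $\Sigma$. Hence $e_\rho=\pm\chi(\Sigma)\neq0$.
\end{proof}

For the rest of this section, fix an isolated hypersurface singularity in $\C^3$ with $p_g=1$ whose link $Y$ is a rational homology sphere. Its Milnor fiber $M$ is a simply-connected Stein domain.

Let $P$ be the intersection lattice of the minimal resolution. It is negative-definite, of rank $s$ say, and $H_1(Y;\Z)\cong P^*/P$. The canonical class $K$ lies in $P$, because the singularity is Gorenstein, and $-3\leq K^2\leq-1$ \cite{Lau}. Durfee's formulas \cite{Dur} give
\begin{equation}\label{eq:durfee}
b_+(M)=2,\qquad\sigma(M)=-8-K^2-s.
\end{equation}
In particular $b_-(M)\geq8$.

We need two known results. The first applies because our singularity is neither a rational double point nor of type $T_{p,q,r}$.

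\begin{thm}[Ebeling \cite{Eb84,Eb87}]\label{thm:ebeling}
The image of $\Theta$ in $\Aut(Q_M)$ has finite index. Moreover, $Q_M$ has a unimodular hyperbolic plane as an orthogonal summand.
\end{thm}

The spin$^c$ structures on $Y$ correspond to the cosets $\xi+2P$ of characteristic elements $\xi\in P^*$. The second result computes their Fr\o yshov invariants.

\begin{thm}[N\'emethi \cite{Nem}]\label{thm:nemethi}
If $\frakt$ corresponds to $\xi+2P$, then
\[
\delta(Y,\frakt)=\max_{\eta\in\xi+2P}\frac{\eta^2+s}{8}.
\]
\end{thm}

In \cite[Section 8]{Nem} this is proved for the Heegaard Floer correction term of an almost rational graph, a class that includes all elliptic singularities with rational homology sphere link. The correction term equals $2\delta$, by the graded isomorphisms between the Floer theories; see \cite{KLT,LiMan} and the references in the latter. The maximum is unchanged by blowing up, so it may be computed on the minimal resolution.

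\begin{thm}\label{thm:criterion}
Suppose that there is a characteristic element $\xi\in P^*$ such that
\begin{equation}\label{eq:criterion}
\eta^2<K^2\quad\text{for all }\eta\in\xi+2P.
\end{equation}
Then $\Theta\cap T(M)$ spans an infinite-dimensional subspace of $H_1(T(M);\Q)$.
\end{thm}

\begin{proof}
Let $\frakt$ be the spin$^c$ structure on $Y$ corresponding to $\xi$. Since $H^3(M,Y;\Z)\cong H_1(M;\Z)=0$, it extends to a characteristic class $c_0$ on $M$.

Let $u,v$ be a basis of the hyperbolic summand in Theorem \ref{thm:ebeling}, with $u^2=v^2=0$ and $u\cdot v=1$. The component of $c_0$ in this summand is divisible by 2. Changing it by an element of $2\Z u+2\Z v$ does not change the restriction to $Y$, so we may assume that it is zero.

For each $m\in\Z$, the class $c_0+2u+2mv$ is characteristic, restricts to $\frakt$, and has square $c_0^2+8m$. As $k(c_0)$ is an integer, one of these classes $c$ has $k(c)=1$. By \eqref{eq:durfee}, Theorem \ref{thm:nemethi} and \eqref{eq:criterion},
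\[
c^2=8+\sigma(M)+8\delta(Y,\frakt)=\max_{\eta\in\xi+2P}\eta^2-K^2<0.
\]
Lemma \ref{lem:lattice} and Theorem \ref{thm:ebeling} now show that $c$ satisfies all the hypotheses of Theorem \ref{thm:general}, with $G=\Theta$.
\end{proof}

\section{Examples}

It remains to check \eqref{eq:criterion} for the two classes of singularities in Theorem \ref{thm:main}. The descriptions of their resolutions used below can be found in \cite{Lau,EW}.

\subsection{Exceptional unimodal singularities}

Each of the fourteen exceptional unimodal singularities has $p_g=1$. It has a resolution consisting of a rational $(-1)$-curve meeting three disjoint rational curves of squares $-p,-q,-r$, so its link is a rational homology sphere. The Dolgachev numbers $(p,q,r)$ are:
\[
\begin{array}{cc|cc|cc}
E_{12}&(2,3,7)&E_{13}&(2,4,5)&E_{14}&(3,3,4)\\
Z_{11}&(2,3,8)&Z_{12}&(2,4,6)&Z_{13}&(3,3,5)\\
Q_{10}&(2,3,9)&Q_{11}&(2,4,7)&Q_{12}&(3,3,6)\\
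&&W_{12}&(2,5,5)&W_{13}&(3,4,4)\\
&&S_{11}&(2,5,6)&S_{12}&(3,4,5)\\
&&&&U_{12}&(4,4,4)
\end{array}
\]

\begin{pro}\label{pro:exceptional}
Condition \eqref{eq:criterion} holds for the eleven singularities in the second and third columns.
\end{pro}

\begin{proof}
In the third column, one blow-down gives the minimal resolution. It consists of three concurrent smooth rational curves, of squares $1-p$, $1-q$, $1-r$. In the second column, two blow-downs give two tangent smooth rational curves, of squares $2-q$, $2-r$.

In either case, denote the curves by $C_1,\dots,C_s$, where $s=3$ or $2$. Write $C_i^2=-2-a_i$, so that $a_i\geq0$, and put $d=\sum a_i$.

Consider the diagonal lattice with orthogonal basis $e_1,\dots,e_s,f_1,\dots,f_d$, each vector of square $-1$. Partition $\{1,\dots,d\}$ into sets $J_i$ of size $a_i$. With the indices of the $e_i$ read modulo $s$, the assignment
\[
C_i\longmapsto e_i-e_{i+1}+\sum_{j\in J_i}f_j
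\]
embeds $P$ isometrically. Put $Z=\sum C_i=\sum f_j$. Adjunction gives $K\cdot C_i=a_i=-Z\cdot C_i$, so $K=-Z$.

Let $\pi$ be the orthogonal projection to $P\otimes\Q$, and set
\[
w=-e_1+e_2+\dots+e_s+Z,\qquad\xi=\pi(w).
\]
Since $w$ is characteristic in the diagonal lattice, $\xi$ is a characteristic element of $P^*$. The vector $\sum e_i$ is orthogonal to $P$, so $\xi=Z-2\pi(e_1)$. Now $\pi(e_1)$ is orthogonal to $Z$, and it is non-zero because $e_1\cdot C_1=-1$. Therefore
\[
\xi^2=Z^2+4\pi(e_1)^2<K^2.
\]

Finally, let $x\in P$. All coordinates of $w+2x$ are odd, and those of $w$ are $\pm1$, so $(w+2x)^2\leq w^2$. The two vectors have the same component orthogonal to $P$. Hence $(\xi+2x)^2\leq\xi^2<K^2$.
\end{proof}

\begin{rmk}
In the first column, $P$ has rank one and is generated by $K$. Every characteristic coset then contains an element of square at least $K^2$. So \eqref{eq:criterion} fails for exactly these three exceptional singularities.
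\end{rmk}

\subsection{Singularities with $K^2=-1$}

\begin{pro}\label{pro:degreeone}
Condition \eqref{eq:criterion} holds if $K^2=-1$ and $H_1(Y;\Z)\neq0$.
\end{pro}

\begin{proof}
As $K^2=-1$, there is an orthogonal splitting $P=\Z K\oplus R$. Then $R^*/R\cong H_1(Y;\Z)$ is non-zero. Choose $y\in R^*\setminus R$ and set $\xi=K+2y$. Every element of $\xi+2P$ has the form $mK+2y'$, with $m$ odd and $y'\in y+R$. Since $y'\neq0$, its square is $-m^2+4(y')^2<-1$.
\end{proof}

For example, consider the bimodal singularities
\begin{align*}
J_{3,p}&:\ x^2+y^3+y^2z^3+z^{9+p}\qquad(p\geq0),\\
E_{18}&:\ x^2+y^3+z^{10},\\
E_{19}&:\ x^2+y^3+yz^7.
\end{align*}
They have $p_g=1$. Their minimal resolutions are the Kodaira configurations $\mathrm I_p^*$, $\mathrm{IV}^*$ and $\mathrm{III}^*$, with the square of one component of multiplicity one lowered to $-3$. Thus $K^2=-1$, and $H_1(Y;\Z)$ has order $4$, $3$ and $2$ respectively.

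\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Theorem \ref{thm:criterion} with Propositions \ref{pro:exceptional} and \ref{pro:degreeone}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:symp}]
The vanishing cycles are Lagrangian spheres, and the generators of $\Theta$ are represented by symplectic Dehn twists. So the image of $T(M,\omega)\to T(M)$ contains $\Theta\cap T(M)$. In dimension four, the square of a Dehn twist is smoothly isotopic to the identity with compact support \cite{Sei}. The map therefore factors through the quotient in the statement. By Theorem \ref{thm:main}, the first rational homology of that quotient has infinite-dimensional image in $H_1(T(M);\Q)$.
\end{proof}

\end{document}
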